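\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\PPC}{\mathrm{PPC}}
\newcommand{\APC}{\mathrm{APC}}

\begin{document}

\title[Counting Stars is Polynomial-Time Optimal]{Counting Stars is Polynomial-Time Optimal\\ for Detecting Any Planted Subgraph,\\ Assuming Partite Planted Clique}
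\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=H_n$ be an \emph{arbitrary} graph with $m$ edges and maximum degree $\Delta$, and fix $p\in(0,1)$. We consider testing $G(n,p)$ against its union with a randomly placed copy of $H$. Star counts are known to succeed when $m\ge n^{1+\eps}$ or $\Delta\ge n^{1/2+\eps}$. Assuming the partite planted clique conjecture at every constant edge density, we prove that \emph{every efficient test} fails when $m\le n^{1-\eps}$ and $\Delta\le n^{1/2-\eps}$. For general $H$, this threshold was previously supported only by lower bounds for low-degree polynomials.

In the hard regime we also show that the best efficient test has distinguishing gap $(1+o(1))\frac mn\sqrt{(1-p)/(\pi p)}$, attained by counting edges, and that the constant-degree likelihood ratio predicts the power of every efficient test up to any inverse polynomial error. These results extend to all uniform hypergraphs. For tests that tolerate added edges, the ordinary planted clique conjecture gives the same threshold for graphs. The main tool is an exact reduction that convolves $H$ with a planted clique instance.
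\end{abstract}

\maketitle

\section{Introduction}

Many testing problems on random graphs seem to have a range of parameters in which a good test exists but no efficient one does. The standard example is planted clique \cite{Jer}. A $k$-clique added to $G(n,1/2)$ can be detected once $k\ge(2+\eps)\log_2n$, while efficient tests are known only for $k=\Omega(\sqrt n)$ \cite{AKS}. Yu, Zadik and Zhang \cite{YZZ} proposed to study this phenomenon for all planted graphs at once. We use their model and also allow hypergraphs. The reader may take $s=2$ throughout.

\begin{definition}[Planted subgraph detection]\label{def:model}
Fix $s\ge2$ and $p\in(0,1)$, and put $N=\binom ns$. Let $H=H_n\subseteq\binom{[n]}s$ have $m\ge1$ edges. Isolated vertices are allowed.
\begin{enumerate}
\item (Null distribution $\QQ$) Each $s$-subset of $[n]$ is an edge independently with probability $p$.
\item (Planted distribution $\PP$) We observe the union of a sample from $\QQ$ with $\sigma(H)$, where $\sigma$ is an independent uniform permutation of $[n]$.
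\end{enumerate}
\end{definition}

\subsection*{Low-degree evidence}
For graphs, \cite{YZZ} proved that a signed star count is optimal among polynomials of constant degree. In particular, star counts succeed if $m=\omega(n)$ or if the maximum degree $\Delta$ is at least $n^{1/2+\eps}$. Elimelech and Huleihel \cite{EH} showed that polynomials of degree $O(\log n)$ fail when $\max\{m,\Delta^2\}$ is polynomially smaller than $n$, and conjectured that all polynomial-time tests fail there. These lower bounds concern one class of tests. General principles for passing from this class to all algorithms have counterexamples \cite{HW,BHJK}.

\subsection*{Absence of reductions}
A reduction from planted clique would apply to every efficient test. If $H$ has at most $n^{1/2-\eps}$ non-isolated vertices, one can obtain it by erasing edges from a partite planted clique. However, the conjectured hard regime contains graphs on almost $n$ vertices, with any internal structure. The known reductions that reach such sizes \cite{MW,HWX,BBH} replace each clique vertex by a block of vertices. They produce cliques, submatrices or random dense subgraphs, and do not produce a prescribed graph. Huleihel \cite{Hul} lists a reduction from planted clique to an arbitrary planted subgraph as an open problem.

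We address three questions.
\begin{quote}
\emph{(Q1) Does the star threshold hold for all efficient tests and all $H$?}\\
\emph{(Q2) Below the threshold, how well can an efficient test do?}\\
\emph{(Q3) What is the threshold for hypergraphs?}
\end{quote}

\subsection*{Main Contributions (Informal)}
We answer these questions under standard types of planted clique assumptions, locating the thresholds up to factors $n^{o(1)}$.
\begin{itemize}
\item Under the partite planted clique conjecture, $m$ and $\Delta$ determine whether $H$ can be detected efficiently (Theorem \ref{thm:main} and Corollary \ref{cor:dichotomy}). This gives a conditional proof of the conjecture of \cite{EH} in the model above, and answers the detection part of the question in \cite{Hul}.
\item In the hard regime, counting edges is optimal up to a factor $1+o(1)$. Constant-degree polynomials account for the power of any efficient test up to any inverse polynomial error.
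\item The same statements hold for hypergraphs, with maximum codegrees in place of $\Delta$. An extension to hypergraphs was proposed in \cite{YZZ}.
\item Under the ordinary planted clique conjecture, the graph threshold holds for all tests that tolerate added edges (Theorem \ref{thm:robust}).
\end{itemize}

\subsection*{Further comparison with previous work}
Our partite assumptions are versions of those introduced by Brennan and Bresler \cite{BB19,BB20}. Splitting one edge indicator into several independent ones is a device from \cite{BBH}. The vertex partition that we use relaxes a harmonious coloring \cite{HK}, in which each pair of colors spans at most one edge. To our knowledge, the convolution that turns such a partition into a reduction is new.

For the clique itself, Hirahara and Shimizu \cite{HS} determined the best efficient distinguishing gap up to a factor $n^{o(1)}$ under the planted clique conjecture. Nagda and Raghavendra \cite{NR} improved this to $1+o(1)$, with a binomial clique size. Our Proposition \ref{prop:amp} adapts their argument to the partite model: remove the low-degree part of a test, apply vertex noise, and use hypercontractivity. Low-degree thresholds for particular planted hypergraphs appear in \cite{DMW,CPR}.

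\section{Main Results}

An \emph{efficient test} is a sequence of randomized Boolean circuits of polynomial size. We use circuits because the sequence $H_n$ is arbitrary and the test may depend on it. We write $A(G)\in[0,1]$ for the probability that the test accepts $G$, and set
\[
\Gap(A)=|\EE_\PP A-\EE_\QQ A|.
\]
The test achieves \emph{strong detection} if $\EE_\PP A\to1$ and $\EE_\QQ A\to0$. Limits may be taken along any infinite set of values of $n$.

Let $L=d\PP/d\QQ$. For a function $F$, let $F^{\le D}$ be its orthogonal projection in $L^2(\QQ)$ onto polynomials of degree at most $D$ in the edge indicators.

\begin{definition}[Light hypergraphs]
For $0\le j<s$, let $\Delta_j$ be the largest number of edges of $H$ containing a given set of $j$ vertices. Thus $\Delta_0=m$. We call $H$ \emph{$\eps$-light} if
\[
\Delta_j\le n^{(s-j)/2-\eps}\qquad\text{for all }0\le j<s .
\]
For graphs this says that $m\le n^{1-\eps}$ and $\Delta\le n^{1/2-\eps}$.
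\end{definition}

\subsection*{Partite planted clique}
Divide $[r]\times[B]$ into the $r$ parts $\{a\}\times[B]$. A vertex set is \emph{transversal} if it meets each part at most once. In the problem $\PPC_s(r,B,q)$ we observe one bit for each transversal set of size $s$. Under the null law the bits are independent $\Ber(q)$. Under the planted law we also choose $z\in[B]^r$ uniformly, put $Z=\{(a,z_a):a\in[r]\}$, and set to $1$ the bits of all subsets of $Z$.

\begin{conjecture}[Partite planted clique]\label{conj:ppc}
Fix $q,\eta\in(0,1)$. There is no sequence with $B\to\infty$ and $r\le B^{1-\eta}$ along which an efficient test achieves strong detection for $\PPC_s(r,B,q)$.
\end{conjecture}

There are $rB$ vertices, so the condition says that the clique size is polynomially below the square root of their number. This is the $k$-partite (hypergraph) planted clique conjecture of \cite{BB20}, stated here for circuits, for every constant density, and with polynomial slack.

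\subsection{Main Result: Optimality Among All Efficient Tests}

\begin{theorem}\label{thm:main}
Fix $s\ge2$, $p\in(0,1)$ and $\eps>0$, and assume Conjecture \ref{conj:ppc} for this $s$. Let $H=H_n$ be any $\eps$-light sequence.
\begin{enumerate}
\item Every efficient test $A$ satisfies
\[
\Gap(A)\le(1+o(1))\,m\sqrt{\frac{1-p}{2\pi pN}}=O(n^{-\eps}).
\]
The test that accepts when there are more than $pN$ edges attains this bound.
\item For every $C>0$ there is $D=D(s,p,\eps,C)$ such that every efficient test $A$ satisfies, for all large $n$,
\[
\bigl|\EE_\PP A-\EE_\QQ[A\,L^{\le D}]\bigr|\le n^{-C}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For graphs the bound in (1) is $(1+o(1))\frac mn\sqrt{(1-p)/(\pi p)}$. It depends on $H$ only through its number of edges. In (2), the degree $D$ does not depend on $H$ or on the exponent in the size of the circuit.
\end{remark}

\subsection{A version under the ordinary conjecture}

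\begin{conjecture}[Planted clique]\label{conj:pc}
Fix $q,\eta\in(0,1)$. There is no sequence with $n\to\infty$ and $k\le n^{1/2-\eta}$ along which an efficient test achieves strong detection between $G(n,q)$ and its union with a uniformly random $k$-clique.
\end{conjecture}

We say that $A$ \emph{detects $H$ robustly} if
\[
\EE_\QQ A\to0\qquad\text{and}\qquad \EE_{G\sim\PP}\Bigl[\min_{G'\supseteq G}A(G')\Bigr]\to1 .
\]
Strong detection by a monotone test is robust. An algorithm that certifies that most samples of $\QQ$ contain no copy of $H$ also gives a robust test.

\begin{theorem}\label{thm:robust}
Assume Conjecture \ref{conj:pc}. Fix $p\in(0,1)$ and $\eps>0$. If $H=H_n$ is an $\eps$-light graph, then no efficient test detects $H$ robustly.
\end{theorem}

\section{Characterization of the Optimal Test}

Define
\[
\rho(H)=\max_{0\le j<s}\frac{\Delta_j}{n^{(s-j)/2}} .
\]

\begin{corollary}\label{cor:dichotomy}
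Fix $s$, $p$ and $\eps>0$, and assume Conjecture \ref{conj:ppc}. If $\rho(H)\ge n^{\eps}$, then thresholding the number of edges or a maximum codegree achieves strong detection. If $\rho(H)\le n^{-\eps}$, then every efficient test has vanishing gap.
\end{corollary}

For graphs, star counts succeed in the first case \cite[Theorem 3.2]{YZZ}. They are therefore optimal among all efficient tests, up to a factor $n^{o(1)}$ in $\rho(H)$. The second part of Theorem \ref{thm:main} has two further consequences.

\begin{corollary}\label{cor:fine}
In the setting of Theorem \ref{thm:main}, fix $C>0$ and let $D$ be the corresponding degree. For every efficient test $A$ and all large $n$, the following hold.
\begin{enumerate}
\item We have $\EE_\PP A\le2\sqrt{\EE_\QQ A}+n^{-C}$. In particular, if a sample of $\QQ$ contains a copy of $H$ with probability $n^{-\omega(1)}$, then every efficient algorithm finds an embedding of $H$ in a sample of $\PP$ with probability $n^{-\omega(1)}$.
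\item Let $H'$ be $\eps$-light, with planted law $\PP'$. If $H$ and $H'$ contain equally many copies of each hypergraph with at most $D$ edges, then $|\EE_\PP A-\EE_{\PP'}A|\le2n^{-C}$.
\end{enumerate}
\end{corollary}

\subsection{Applications}
All hardness statements below assume Conjecture \ref{conj:ppc}. The exponents are positive constants.

\subsection*{Regular graphs}
Let $H$ be any $d$-regular graph on $k$ vertices, with $d=n^{\alpha+o(1)}$ and $k=n^{\beta+o(1)}$. Detection is easy if $\alpha+\beta>1$ and hard if $\alpha+\beta<1$. The threshold is the same for disjoint cliques, powers of cycles, and expanders. Exhaustive search succeeds in both cases, since $\QQ$ contains a copy of $H$ with probability at most $n^kp^{kd/2}=o(1)$.

\subsection*{Projective planes}
Let $H$ be the incidence graph of a projective plane of order $n^{\alpha+o(1)}$. The threshold is $\alpha=1/3$. Thus a planted plane with $n^{2/3-\eps}$ points is hard to detect.

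\subsection*{Steiner triple systems}
Let $s=3$ and let $H$ be a Steiner triple system on $n^{\beta+o(1)}$ points. Then $m=n^{2\beta+o(1)}$, $\Delta_1=n^{\beta+o(1)}$ and $\Delta_2=1$. The threshold is $\beta=3/4$.

\section{Tightness of Theorem \ref{thm:main}}

\subsection*{The degree conditions}
None of the exponents in the definition of lightness can be increased. The following bound is elementary, and for graphs it is known \cite{EH}.

\begin{lemma}\label{lem:easy}
Suppose that $m=\omega(n^{s/2})$, or that for some fixed $1\le j<s$,
\[
\Delta_j\ge\frac{3}{1-p}\sqrt{s\,n^{s-j}\log n}.
\]
Then an efficient monotone test achieves strong detection.
\end{lemma}

Our lower bounds say nothing about the window $\rho(H)=n^{o(1)}$.

\subsection*{The assumptions}
When $H$ is a clique, Theorem \ref{thm:main} implies Conjecture \ref{conj:pc} at density $p$. A theorem covering all constant $p$ therefore requires hardness at all constant densities. For given $s,p,\eps$, our proof uses Conjecture \ref{conj:ppc} at a single constant density $q=q(s,p,\eps)<p$. We do not know whether $q=p$ would suffice. Nor do we know whether Conjecture \ref{conj:pc} implies Conjecture \ref{conj:ppc} for graphs.

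\section{Getting Started for Proof Sections}

\subsection*{Fourier expansions}
For independent $\Ber(q)$ bits $W_e$, the functions
\[
\chi_S(W)=\prod_{e\in S}\frac{W_e-q}{\sqrt{q(1-q)}}
\]
form an orthonormal basis. We write $f=\sum_S\widehat f(S)\chi_S$. Our coordinates $e$ are always sets of vertices. If $v(S)$ is the number of vertices covered by $S$, then $|S|\le2^{v(S)}$.

\begin{fact}\label{fact:anti}
If $h$ has degree at most $d$ in independent $\Ber(q)$ bits, then
\[
\Pr\bigl(|h|\ge\tfrac12\|h\|_2\bigr)\ge\tfrac9{16}(\lambda/9)^d,\qquad\lambda=\min\{q,1-q\}.
\]
\end{fact}

This follows from the hypercontractive bound $\EE h^4\le(9/\lambda)^d(\EE h^2)^2$ of \cite[Theorem 10.21]{OD} and the Paley--Zygmund inequality.

\subsection*{The augmented problem}
Define $\APC(r,B,q)$ like $\PPC_s(r,B,q)$, but with one bit for every nonempty transversal set of size \emph{at most} $s$. Under the planted law, the bits of all subsets of $Z$ are again set to $1$. We write $\EE_0$ and $\EE_1$ for expectation under the null and planted laws of this problem. A transversal set is specified by a set of parts $T\subseteq[r]$ and a vector $y\in[B]^T$. We denote its bit by $W_{T,y}$.

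\subsection*{Precision}
Our circuits use real constants and sample from elementary distributions. Polynomially many bits give exponentially small rounding and total variation errors. Every estimate in which this matters has inverse polynomial slack, so we describe the circuits with exact arithmetic and sampling.

\subsection*{Parameters}
A light hypergraph with at least one edge has $\eps\le1/2$. We set
\begin{equation}\label{eq:par}
r=\bigl\lceil n^{1/2-\eps/(2s)}\bigr\rceil,\qquad B=\lfloor n/r\rfloor,\qquad \eta=\eps/s .
\end{equation}
For large $n$ we have $r\le\sqrt n\le B$ and $r\le B^{1-\eta}$. Lightness gives
\begin{equation}\label{eq:light}
\Delta_j\le r^{s-j}n^{-\eps/2}\qquad(0\le j<s).
\end{equation}

\section{Proof of Main Theorem}

\subsection{Proof Strategy}
Consider graphs first. Split $[n]$ into $r$ parts and view each part as a cyclic group. The hidden clique specifies one number $z_a$ for each part $a$. Rotating each part by its number moves $H$ to an isomorphic copy. We plant this copy without knowing $z$.

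The position of a rotated edge between parts $a$ and $b$ depends only on $(z_a,z_b)$. The clique instance contains a random table, indexed by the possible values of this pair, whose entry at the true value is $1$. We write the whole table into the output, translated by the position of the edge. The true rotated edge is then present, and the other entries look like noise.

Edges between the same two parts need independent tables. A constant number of these can be made from one table of smaller constant density. So we need each pair of parts to span $O(1)$ edges of $H$. This can be arranged when $m$ and $\Delta^2$ are polynomially smaller than $r^2$, and we may take $r$ almost as large as $\sqrt n$. These conditions are exactly lightness.

The reduction changes polynomial degrees by at most a constant factor. It therefore transfers to $H$ the statement that only the low-degree part of an efficient test matters. We prove that statement for the augmented problem by amplification.

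\subsection{Key Lemmas}

The first proposition is unconditional.

\begin{proposition}[Exact reduction]\label{prop:red}
There are constants $\mu\in\mathbb N$ and $q\in(0,1)$, depending only on $s,p,\eps$, with the following property. For every $\eps$-light $H$ and all large $n$, with $r,B$ as in \eqref{eq:par}, there is an efficient randomized map from instances $W$ of $\APC(r,B,q)$ to hypergraphs $G$ on $[n]$ such that:
\begin{enumerate}
\item the null law is mapped to $\QQ$ and the planted law is mapped to $\PP$;
\item under the null law, $\EE[\chi_S(W)\mid G]$ has degree at most $\mu|S|$ for every $S$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Amplification]\label{prop:amp}
Assume Conjecture \ref{conj:ppc}. For all $q,\eta\in(0,1)$ and $C>0$ there is $D_0$ with the following property. Consider $\APC(r,B,q)$ along a sequence with $B\to\infty$ and $r\le B^{1-\eta}$. Let $f(W)=\EE_\omega\Phi(W,\omega)$, where $\Phi$ is computed by a polynomial-size circuit with internal randomness $\omega$, and $|\Phi|\le B^{O(1)}$. If
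\[
\EE_0f^2\le1\qquad\text{and}\qquad\widehat f(S)=0\ \text{ whenever }|S|\le D_0,
\]
then $|\EE_1f|\le B^{-C}$ for all large $B$.
\end{proposition}

\subsection{Auxiliary Lemmas}

Put $K=\lceil2s/\eps\rceil$ and $\mu=2^{sK}$. Call a partition $[n]=U_1\sqcup\dots\sqcup U_r$ \emph{good} if every part has size $B$ or $B+1$, and every union of $s$ parts contains at most $\mu$ edges of $H$.

\begin{lemma}\label{lem:color}
Let $H$ be $\eps$-light. Color its non-isolated vertices randomly with $r$ colors. Suppose that for every set $X$ of these vertices and every set $T$ of $s$ colors,
\begin{equation}\label{eq:spread}
\Pr(\text{all vertices of $X$ have colors in }T)\le(2s/r)^{|X|}.
\end{equation}
Then with probability $1-o(1)$, for every such $T$, at most $\mu$ edges have all their colors in $T$. In particular, a good partition exists for large $n$.
\end{lemma}

\begin{proof}
Call a sequence of edges $(e_1,\dots,e_K)$ \emph{growing} if each $e_i$ has a vertex outside $e_1\cup\dots\cup e_{i-1}$. Any family of more than $\mu$ edges contains a growing sequence. Indeed, the union of fewer than $K$ edges contains at most $2^{sK}$ edges, so the sequence can be chosen greedily.

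Fix $T$. By \eqref{eq:spread}, the expected number of growing sequences colored within $T$ is at most
\[
\sum_{(e_1,\dots,e_K)\text{ growing}}(2s/r)^{|e_1\cup\dots\cup e_K|}.
\]
Choose the edges one at a time. There are at most $2^{sK}$ choices for the intersection of $e_i$ with the earlier edges. If this intersection has size $j<s$, there are at most $\Delta_j$ choices for $e_i$, and the weight is multiplied by $(2s/r)^{s-j}$. By \eqref{eq:light}, the sum is at most
\[
\bigl(2^{sK}(2s)^sn^{-\eps/2}\bigr)^K=O(n^{-s}).
\]
A union bound over the at most $r^s\le n^{s/2}$ sets $T$ proves the first claim.

For the second, take a uniformly random partition with prescribed part sizes in $\{B,B+1\}$. A union of $s$ parts has at most $2sn/r$ vertices, so \eqref{eq:spread} holds.
\end{proof}

The next lemma uses the expansion of the low-degree likelihood ratio by shapes, as in \cite{YZZ}. Put $\kappa=\sqrt{(1-p)/p}$, and let $\chi_e$ be the character of the single edge $e$ under $\QQ$.

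\begin{lemma}\label{lem:ldlr}
Let $H$ be $\eps$-light and fix $D\ge1$. Then
\[
\bigl\|L^{\le D}-1-L_1\bigr\|_{L^2(\QQ)}=O\Bigl(n^{-\eps}\frac m{\sqrt N}\Bigr),
\qquad\text{where }L_1=\frac{\kappa m}N\sum_e\chi_e .
\]
\end{lemma}

\begin{proof}
Conditioning on the planted copy gives
\begin{equation}\label{eq:coef}
\widehat L(S)=\EE_\PP\chi_S=\kappa^{|S|}\Pr\bigl(S\subseteq\sigma(H)\bigr).
\end{equation}
The terms of degree zero and one are therefore $1$ and $L_1$.

Fix a shape, meaning a hypergraph without isolated vertices, with $2\le k\le D$ edges and $v$ vertices. Let $M$ count its injective embeddings into $H$, and write $(n)_v=n(n-1)\cdots(n-v+1)$. For a set $S$ of this shape, the probability in \eqref{eq:coef} is $M/(n)_v$. There are at most $(n)_v$ such sets. Their total contribution to the squared norm is thus at most $\kappa^{2k}M^2/(n)_v$.

Order the edges of the shape, and let $j_i$ be the number of vertices of the $i$th edge that lie in earlier edges. Then $v=\sum_i(s-j_i)$ and $M\le\prod_{i:j_i<s}s!\,\Delta_{j_i}$. Hence
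\[
\frac{M^2}{(n)_v}=O\Bigl(\prod_{i:j_i<s}\frac{\Delta_{j_i}^2}{n^{s-j_i}}\Bigr).
\]
The first factor is $m^2/n^s$, and each other factor is at most $n^{-2\eps}$. There is at least one other factor because $j_2<s$. Summing over the finitely many shapes proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: Putting it all together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with (2). Take $\mu$ and $q$ from Proposition \ref{prop:red}. Take $D_0\ge1$ from Proposition \ref{prop:amp} with exponent $2C$, and set $D=\mu D_0$. Given an efficient test $A$, define
\[
F=A-A^{\le D},\qquad f(W)=\EE[F(G)\mid W],
\]
where $G$ is the output of the reduction on $W$.

We check the hypotheses of Proposition \ref{prop:amp}. The polynomial $A^{\le D}$ has $n^{O(1)}$ Fourier coefficients, each of absolute value at most $1$. We store them in the circuit. Let $\Phi$ run the reduction, run the test once on $G$, and subtract $A^{\le D}(G)$ from its output. This circuit has polynomial size and polynomially bounded output, and its mean is $f(W)$. By Jensen's inequality,
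\[
\EE_0f^2\le\EE_\QQ F^2\le\EE_\QQ A^2\le1 .
\]
For $|S|\le D_0$ we have
\[
\widehat f(S)=\EE_\QQ\bigl[F(G)\,\EE[\chi_S(W)\mid G]\bigr]=0,
\]
because the inner expectation has degree at most $D$ and $F$ is orthogonal to such polynomials.

Proposition \ref{prop:amp} now gives $|\EE_1f|\le B^{-2C}\le n^{-C}$. Since the reduction maps the planted law to $\PP$,
\[
\EE_1f=\EE_\PP A-\EE_\QQ[A^{\le D}L]=\EE_\PP A-\EE_\QQ[A\,L^{\le D}].
\]
This proves (2).

For (1), apply (2) with $C=s$ and use Lemma \ref{lem:ldlr}. As $m\ge1$, we obtain
\begin{equation}\label{eq:first}
\EE_\PP A-\EE_\QQ A=\EE_\QQ[AL_1]+o\bigl(m/\sqrt N\bigr).
\end{equation}
Since $0\le A\le1$ and $\EE_\QQ L_1=0$, we have $|\EE_\QQ[AL_1]|\le\frac12\EE_\QQ|L_1|$. Equality holds for $A=\mathbf 1\{L_1>0\}$, which is the edge count test in the statement. The variables $N^{-1/2}\sum_e\chi_e$ have variance $1$ and converge in law to a standard Gaussian. Therefore
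\[
\tfrac12\EE_\QQ|L_1|=(1+o(1))\frac{\kappa m}{\sqrt{2\pi N}} .
\]
Together with \eqref{eq:first}, this proves (1).
\end{proof}

\subsection{Proof of Key Lemmas}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Fix a good partition, and identify each $U_a$ with the cyclic group $\mathbb Z/|U_a|\mathbb Z$. For $z\in[B]^r$, let $\tau_z$ be the permutation of $[n]$ that adds $z_a$ to every element of $U_a$.

For an $s$-set $e$, let $T(e)$ be the set of indices of the parts that it meets. The set $\tau_z(e)$ depends only on the restriction of $z$ to $T(e)$. For $y\in[B]^{T(e)}$, denote the corresponding translate by $e+y$. At most $\mu$ edges of $H$ share a value of $T(e)$. Give these edges distinct labels $\ell(e)\in[\mu]$.

For an $s$-set $e'$, define
\[
I(e')=\bigl\{(e,y):e\in H,\ y\in[B]^{T(e)},\ e+y=e'\bigr\}.
\]
We claim that $|I(e')|\le\nu:=\mu s^s$. Any pair in $I(e')$ has $T(e)=T(e')$, which leaves at most $\mu$ choices for $e$. For $a\in T(e)$, fix a vertex $u\in e\cap U_a$. Then $u+y_a\in e'$. The elements of $[B]$ are distinct modulo $|U_a|$, so there are at most $s$ choices for $y_a$. This proves the claim. Set
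\[
\theta=1-(1-p)^{1/\nu},\qquad q=\theta^\mu .
\]

The reduction has three steps.
\begin{enumerate}
\item[(i)] \emph{Split.} Independently for each input bit $W_{T,y}$, generate bits $X^1_{T,y},\dots,X^\mu_{T,y}$. If $W_{T,y}=1$, set them all to $1$. Otherwise sample independent $\Ber(\theta)$ bits conditioned on not all being $1$.
\item[(ii)] \emph{Convolve.} For each $s$-set $e'$, let $G^\circ_{e'}$ be the OR of the bits
\[
X^{\ell(e)}_{T(e),y},\qquad(e,y)\in I(e'),
\]
and of $\nu-|I(e')|$ fresh $\Ber(\theta)$ bits.
\item[(iii)] \emph{Relabel.} Output $G=\sigma(G^\circ)$ for a uniform permutation $\sigma$ of $[n]$.
\end{enumerate}
These steps take polynomial time. The pair $(T(e),\ell(e))$ determines the edge $e$, so each split bit is used at most once in step (ii).

\smallskip\noindent\emph{Null law.}
Since $q=\theta^\mu$, the split bits are independent $\Ber(\theta)$, and $W_{T,y}$ is the AND of its split bits. The coordinates of $G^\circ$ are ORs of disjoint groups of $\nu$ independent bits. They are therefore independent $\Ber(p)$, and $G\sim\QQ$.

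\smallskip\noindent\emph{Planted law.}
Condition on $z$. The split bits with $y=z|_T$ are forced to equal $1$, and all others are independent $\Ber(\theta)$. The group of $e'$ contains a forced bit exactly when $e'=e+z|_{T(e)}=\tau_z(e)$ for some $e\in H$. Thus $G^\circ$ contains $\tau_z(H)$, and its other coordinates are independent $\Ber(p)$. The permutation $\sigma\tau_z$ is uniform, so $G\sim\PP$.

\smallskip\noindent\emph{Degrees.}
Work under the null law. The function $\chi_S(W)$ depends on $\mu|S|$ split bits. Given $G^\circ$, the groups in step (ii) remain independent, and the law of each depends only on its own OR. The unused split bits are independent of all groups. Hence $\psi(G^\circ)=\EE[\chi_S(W)\mid G^\circ]$ depends on at most $\mu|S|$ coordinates. Under the null law $\sigma$ is independent of $G$, so
\[
\EE[\chi_S(W)\mid G]=\EE_\sigma\,\psi(\sigma^{-1}G).
\]
This is a polynomial of degree at most $\mu|S|$.
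\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:amp}]
Choose an integer $K_0$ with $\eta K_0/4\ge2C+s$, and set $D_0=2^{K_0}$. Suppose that $|\EE_1f|>B^{-C}$ along an infinite subsequence. Fix a constant $C'$ with $|\Phi|\le B^{C'}$, and put
\[
t=\lceil B^{\eta/4}\rceil,\qquad b=\lfloor B/t\rfloor .
\]
We first build a test for $\APC(rt,b,q)$, and then use it to contradict Conjecture \ref{conj:ppc}.

\smallskip\noindent\emph{Step 1: a random embedding.}
Let $Y$ be an instance of $\APC(rt,b,q)$, with its parts indexed by $[r]\times[t]$. Independently for each $a\in[r]$, choose a uniform $j_a\in[t]$ and a uniform injection $\varphi_a:[b]\to[B]$. Call the parts $(a,j_a)$ \emph{selected}. Let $\iota$ be the map that sends vertex $u$ of the selected part $(a,j_a)$ to $(a,\varphi_a(u))$.

Copy the bits supported on selected parts along $\iota$, and fill all other coordinates with fresh $\Ber(q)$ bits. This gives an instance $W$ of $\APC(r,B,q)$. If $Y$ is null, then $W$ is null. If $Y$ is planted at any fixed location, then $W$ has the planted law with a uniform location. Define
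\[
h_\iota(Y)=\EE[f(W)\mid Y,\iota],\qquad g(Y)=\EE_\iota h_\iota(Y).
\]

\smallskip\noindent\emph{Step 2: $g$ is small under the null law.}
Averaging over the fresh bits removes every character of $f$ that covers a vertex outside the image of $\iota$. The other characters are only relabeled. A given set of $v$ vertices lies in the image with probability at most $(b/B)^v\le t^{-v}$. Every $S$ with $\widehat f(S)\ne0$ has $|S|>2^{K_0}$, and hence $v(S)>K_0$. By Jensen's inequality and Parseval's identity,
\begin{equation}\label{eq:null}
\EE_0g^2\le\EE_\iota\EE_0h_\iota^2\le\sum_S\widehat f(S)^2t^{-v(S)}\le t^{-K_0}\le B^{-2C-s}.
\end{equation}

\smallskip\noindent\emph{Step 3: $g$ is often large under the planted law.}
Fix the hidden set $Z$ of $Y$. The bits of sets not contained in $Z$ are independent $\Ber(q)$. Call them \emph{free}. In this step, norms and Fourier expansions refer to the free bits.

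For a set $S$ of free coordinates, let $u(S)$ be the number of vertices outside $Z$ that it covers. Let $w(S)$ be the number of parts that it meets. Then $v(S)\le u(S)+w(S)$. Choose a constant integer $K_1$ with $B^{2C'}t^{-K_1}\le B^{-2C-1}$. Split the Fourier expansion as $g=g_0+g_1+g_2$, where
\begin{itemize}
\item $g_1$ contains the terms with $u(S)>K_1$;
\item $g_2$ contains the terms with $u(S)\le K_1$ and $w(S)>K_1$;
\item $g_0$ contains the remaining terms, and so has degree at most $2^{2K_1}$.
\end{itemize}

To bound $g_1$, condition on the selected parts and on the hidden set $Z'$ of $W$. Let $f^{Z'}$ be $f$ with the bits of subsets of $Z'$ fixed to $1$. Then $\|f^{Z'}\|_2\le B^{C'}$. The function $h_\iota$ is obtained from $f^{Z'}$ by keeping the characters supported in the image of $\iota$ and relabeling them. Under this relabeling, vertices outside $Z'$ correspond to vertices outside $Z$.

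Given the conditioning, the image contains a uniform $(b-1)$-subset of the $B-1$ non-hidden vertices in each part, independently across parts. So it contains a given set of $u$ vertices outside $Z'$ with probability at most $((b-1)/(B-1))^u\le t^{-u}$. Jensen's inequality and Parseval's identity give
\[
\|g_1\|_2^2\le\EE_\iota\sum_{S:\,u(S)>K_1}\widehat{h_\iota}(S)^2\le B^{2C'}t^{-K_1}.
\]

To bound $g_2$, note that $\widehat{h_\iota}(S)=0$ unless all parts met by $S$ are selected. This event has probability at most $t^{-w(S)}$. By Cauchy--Schwarz,
\[
\widehat g(S)^2\le t^{-w(S)}\,\EE_\iota\widehat{h_\iota}(S)^2 .
\]
Summing over $S$ gives $\|g_2\|_2^2\le t^{-K_1}\EE_\iota\|h_\iota\|_2^2\le B^{2C'}t^{-K_1}$.

Thus $\|g_1+g_2\|_2^2\le2B^{-2C-1}$, and Markov's inequality gives $|g_1+g_2|\le B^{-C}/4$ with probability $1-O(1/B)$. By Step 1, the mean of $g_0$ is $\EE_1f$, so $\|g_0\|_2>B^{-C}$. Fact \ref{fact:anti} shows that $|g_0|\ge B^{-C}/2$ with probability at least a constant $c>0$ that does not depend on $Z$ or $B$. Consequently, for large $B$ and every $Z$,
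\begin{equation}\label{eq:planted}
\Pr\bigl(|g(Y)|\ge B^{-C}/4\ \big|\ Z\bigr)\ge c/2 .
\end{equation}

\smallskip\noindent\emph{Step 4: a test for the augmented problem.}
Given $Y$, average $\lceil B^{2C+2C'+1}\rceil$ independent samples of $\Phi(W,\omega)$, using a new embedding each time. By Hoeffding's inequality, the average is within $B^{-C}/32$ of $g(Y)$ except with probability $e^{-\Omega(B)}$. Accept if its absolute value is at least $B^{-C}/8$.

By \eqref{eq:null} and Markov's inequality, this test accepts a null instance with probability $O(B^{-s})$. By \eqref{eq:planted}, it accepts a planted instance with probability at least $c/3$, for every hidden set.

\smallskip\noindent\emph{Step 5: a test for partite planted clique.}
Put $\Lambda=\lceil\log B\rceil$ and $R=\Lambda(rt+s-1)$. Given an instance of $\PPC_s(R,b,q)$, divide its parts into $\Lambda$ equal groups. In each group, set aside $s-1$ parts, and enumerate all $b^{s-1}$ choices of one vertex from each of them, say $x_1,\dots,x_{s-1}$.

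For each choice, form an instance $Y$ of $\APC(rt,b,q)$ on the other parts of the group. The bit $Y_e$ is the input bit of $e\cup\{x_1,\dots,x_{s-|e|}\}$. Distinct sets $e$ use distinct input bits. Run the test of Step 4 on each of these instances, and accept if any run accepts.

Under the null law every $Y$ is null, so the acceptance probability is $O(\Lambda b^{s-1}B^{-s})=o(1)$. Under the planted law, condition on the hidden set. In each group, choosing the hidden vertices as $x_1,\dots,x_{s-1}$ gives a planted instance. These $\Lambda$ instances are independent. The acceptance probability is therefore at least $1-(1-c/3)^\Lambda=1-o(1)$.

Finally, $R=O(B^{1-3\eta/4}\log B)$ and $b=\Theta(B^{1-\eta/4})$, so $R\le b^{1-\eta/4}$ for large $B$. The whole circuit has size polynomial in $b$. This contradicts Conjecture \ref{conj:ppc}.
\end{proof}

\section{Proof of the Version Under the Ordinary Conjecture}

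\begin{proof}[Proof of Theorem \ref{thm:robust}]
Here $s=2$. We first find a good partition with no edge of $H$ inside a part. Color the at most $2m$ non-isolated vertices one at a time. Give each a uniformly random color among those not used on its earlier neighbors. Since $\Delta\le r/2$ for large $n$, each color has conditional probability at most $2/r$ at every step. Hence \eqref{eq:spread} holds and Lemma \ref{lem:color} applies.

Each color class is stochastically dominated by a binomial variable with mean $4m/r=o(B)$. By a Chernoff bound and a union bound, all classes have at most $B$ vertices with probability $1-o(1)$. Fix a coloring with this property and the property in Lemma \ref{lem:color}. Add the isolated vertices to the classes to make all sizes $B$ or $B+1$. This is the required partition.

With this partition, the reduction of Proposition \ref{prop:red} uses only the bits of pairs of vertices in different parts. It can therefore be applied to any graph on $[r]\times[B]$. It maps $G(rB,q)$ to $\QQ$.

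Now add a uniformly random clique of size $k=\lceil2r\log r\rceil$ to the input. By \eqref{eq:par}, $k\le(rB)^{1/2-\eta'}$ for some constant $\eta'>0$. A given part misses the clique with probability at most $(1-1/r)^k\le r^{-2}$. So with probability $1-o(1)$ the clique meets every part. Condition on such a clique, and choose a subset $Z$ of it with one vertex in each part.

The split bits can be generated by sampling independent $\Ber(\theta)$ bits and then setting to $1$ those of all pairs inside the clique. If we did this only for pairs inside $Z$, the output would have law $\PP$, by the proof of Proposition \ref{prop:red}. Steps (ii) and (iii) are monotone in the split bits. The actual output is thus coupled to contain a graph with law $\PP$.

A robust test accepts this output with probability $1-o(1)$, and accepts the null output with probability $o(1)$. Composing it with the reduction contradicts Conjecture \ref{conj:pc}.
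\end{proof}

\section{Proofs of Tightness and of the Corollaries}

\begin{proof}[Proof of Lemma \ref{lem:easy}]
The edge count has variance at most $N$ under both laws, and its two means differ by $(1-p)m$. If $m=\omega(n^{s/2})$, Chebyshev's inequality shows that thresholding at the midpoint succeeds.

In the other case, put $N_j=\binom{n-j}{s-j}$ and $\xi=\sqrt{sN_j\log n}$. Accept if some $j$-set lies in more than $pN_j+\xi$ edges. By Hoeffding's inequality, this has probability at most $n^{j-2s}$ under $\QQ$. Under $\PP$, consider the image of a $j$-set of degree $\Delta_j$ in $H$. Its degree is distributed as $\Delta_j+\mathrm{Bin}(N_j-\Delta_j,p)$. The mean is $pN_j+(1-p)\Delta_j\ge pN_j+3\xi$, so Hoeffding's inequality shows that the test accepts with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
If $\rho(H)\ge n^\eps$, apply Lemma \ref{lem:easy}, using for each $n$ an index $j$ that attains the maximum. If $\rho(H)\le n^{-\eps}$, then $H$ is $\eps$-light and Theorem \ref{thm:main} applies.
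\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fine}]
Lemma \ref{lem:ldlr} gives $\|L^{\le D}\|_2=1+o(1)$. Since $A^2\le A$, Cauchy--Schwarz gives $\EE_\QQ[AL^{\le D}]\le2\sqrt{\EE_\QQ A}$ for large $n$. Theorem \ref{thm:main}(2) now yields the inequality in (1). For the statement about finding an embedding, let $A$ run the algorithm and accept if its output is a valid embedding. Then $\EE_\QQ A=n^{-\omega(1)}$, and $C$ is arbitrary.

For (2), formula \eqref{eq:coef} shows that $H$ and $H'$ have the same $L^{\le D}$. Apply Theorem \ref{thm:main}(2) to both.
\end{proof}

\section{Conclusion and Future Directions}

At constant edge density, partite planted clique hardness implies the conjectured computational threshold for every planted graph, and gives the threshold for every uniform hypergraph. It also determines the best efficient test below the threshold. Several questions remain.
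\begin{enumerate}
\item Can Theorem \ref{thm:main} at $p=1/2$ be derived from Conjecture \ref{conj:pc} at density $1/2$? Our proof uses the partite structure to plant exactly one copy of $H$, and the smaller density to split bits.
\item What happens when $\rho(H)=n^{o(1)}$, or when $p$ tends to $0$ or $1$ polynomially fast? The star thresholds of \cite{YZZ} cover $p\to1$, where our reduction is not tight.
\item Finding $H$ is expected to remain hard for many graphs with $m\gg n$ \cite{Hul}. Detection is easy there, so Corollary \ref{cor:fine} does not apply. Can this hardness be derived from planted clique?
\end{enumerate}

\end{document}
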